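\documentclass[11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\hSig}{\widehat\Sigma}
\newcommand{\hlam}{\widehat\lambda}
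\newcommand{\hphi}{\widehat\varphi}
\newcommand{\Jss}{J_{\mathrm{ss}}}
\newcommand{\Bss}{B_{\mathrm{ss}}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\diag}{diag}

\title{$\hbar$-resurgence of isomonodromic deformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the formal power series solutions in $\hbar$ of a singularly perturbed nonlinear differential or difference system are resurgent, away from its turning points, whenever the system has a faithful Lax pair. The Borel singularities are periods of the spectral curve. The theorem covers the Jimbo--Miwa--Ueno equations in every rank and with any number of poles. It extends to formal slow manifolds and to the Birkhoff normal form. The proof characterizes a formal solution by the vanishing of finitely many derivatives of quantum periods.
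\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Exact WKB analysis for nonlinear equations}
Kuwagaki's $\hbar$-Riemann--Hilbert correspondence \cite{Ku} describes a linear $\hbar$-differential equation by topological data carried by its spectral curve. In higher rank, its link with exact WKB analysis rests on the conjectures of \cite[\S16.2]{Ku}. The first of them says that WKB solutions are resurgent in the sense of \'Ecalle \cite{Ec}, that is, their Borel transforms can be continued endlessly.

Families of linear equations with constant monodromy are governed by nonlinear equations: the Painlev\'e equations, the Garnier and Schlesinger systems, and in general the equations of Jimbo--Miwa--Ueno \cite{JMU}. Kawai and Takei \cite{KT} began the exact WKB analysis of such equations. Its extension to higher order became a programme of the Kyoto school \cite{KKNT,T2}. The basic objects are the power series solutions in $\hbar$, called $0$-parameter solutions, and the instanton-type solutions built on them. In general these series diverge.

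The analytic results so far concern mainly one degree of freedom. Borel summability for the six Painlev\'e equations is proved in \cite{KK,ALM}, and resurgence for Painlev\'e I in \cite{AMNO1}. For general systems, Nikolaev \cite{N1} proves summability on domains satisfying a geometric condition on the characteristics. In this paper we prove resurgence for any number of degrees of freedom and any rank.

\subsection{Resonance and isomonodromy}
Let $\nu_j(t)$ be the eigenvalues of the linearized equation. The nonlinear terms couple the exponentials $\exp(\hbar^{-1}\int\sum k_j\nu_j\,dt)$. Every solution of $\sum k_j\nu_j(t)=\nu_i(t)$ is therefore a potential turning point. With several degrees of freedom these points can be dense, so the equation itself gives no reason to expect isolated Borel singularities.

We avoid the nonlinear equation altogether. We fix the time and look at the formal spectral projectors of the linear problem. They usually have poles at the turning points in the spectral variable $x$. Along a formal solution, certain sums of them have none. We show that finitely many of these conditions determine the formal solution, and that each condition is a derivative of a quantum period. Thus the formal solution solves an implicit equation made of quantum periods. It remains to prove that quantum periods are resurgent, uniformly in parameters and for arbitrary turning points.

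\begin{remark}[Sources of the ideas]
The regularity at double turning points along a $0$-parameter solution was found by Kawai--Takei \cite{KT}; see also \cite{KKNT,AMNO2}, and \cite{BBE} for projectors. Moving the cycles of the iterated integrals that represent parallel transport is Simpson's method \cite{S1,S2}. Our way of moving them is close to Sauzin's treatment of convolutions \cite{Sa}. Section~\ref{sec:res} adapts Kamimoto--Sauzin \cite{KS} to Banach spaces. Residue formulas for symplectic forms like the one in Section~\ref{sec:lax} are familiar from Krichever's work \cite{Kr}.
\end{remark}

\subsection{Main players}
Let $F(q,t,\hbar)\in\bC^d$ be holomorphic near the origin of $\bC^d\times\bC\times\bC$, with $F(0)=0$. We consider one of the systems
\begin{align}
\hbar\,\frac{dq}{dt}&=F(q,t,\hbar),\label{eq:ode}\\
q(t+\hbar)-q(t)&=F(q(t),t,\hbar).\label{eq:diff}
\end{align}
Put $J=\partial_qF(0)$ and write $\bC^d=V_0\oplus V_1$, where $J$ is nilpotent on $V_0$ and invertible on $V_1$. Write $q=(q',q'')$ accordingly. There is a unique formal invariant manifold
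\[
q''=h(q',t,\hbar),\qquad h(0)=0,
\]
found degree by degree. It is called the \emph{slow manifold}. If $J$ is invertible, that is, if $t=0$ is not a turning point of the system, then $q=h(t,\hbar)$ is the $0$-parameter solution.

A \emph{Lax pair} expresses the system as a compatibility condition for a linear operator $\hbar\partial_x+A(x,q,t,\hbar)$ on a compact Riemann surface. We require $A_0=A(x,0,0,0)$ to be meromorphic with generically distinct eigenvalues. The pair is \emph{faithful} if no nonzero direction in $V_1$ changes $A_0$ only by local holomorphic conjugations. This condition excludes fake Lax pairs, such as those independent of $q$. The precise definitions are in Section~\ref{sec:lax}.

The \emph{period group} $\Pi\subset\bC$ consists of the integrals of $\lambda\,dx$ over cycles on the spectral curve $\det(\lambda-A_0)=0$. At a turning point or a pole, a cycle may pass between two sheets whose difference is integrable there. This group is finitely generated, and it is often dense in $\bC$. We write $\Pi(r)$ for the finite set of its elements of word length at most $r$.

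A series in $\hbar$ is \emph{$\Pi$-resurgent} if its Borel transform converges and, for some $\kappa$, every singularity reached by a path of length at most $L$ lies in $\Pi(\kappa L)$. Definition~\ref{def:param} extends this notion to series with further variables. It implies that each Taylor coefficient in those variables is $\Pi$-resurgent.

\subsection{Main results}

\begin{theorem}\label{thm:main}
Suppose that \eqref{eq:ode} or \eqref{eq:diff} has a faithful Lax pair. Then its slow manifold $h$ is $\Pi$-resurgent.

In particular, suppose that $J$ is invertible. Then the Borel transform of the $0$-parameter solution $h(0,\hbar)$ converges. Moreover, there is $\kappa>0$ such that, for every $L$, it continues analytically along every path of length at most $L$ which avoids the finite set $\Pi(\kappa L)$ after leaving $0$.
\end{theorem}

No assumption is made on resonances among the eigenvalues of $J$, on the singularities of the spectral curve, or on the poles.

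The second theorem concerns the general formal solution. A Lax pair defines a skew-symmetric \emph{residue form} $\Omega$ on $V_1$ (Definition~\ref{def:omega}). Let $\Jss$ be the semisimple part of $J$.

\begin{theorem}\label{thm:birkhoff}
Suppose that \eqref{eq:ode} is Hamiltonian for a constant symplectic form $\omega$, that $J$ is invertible, and that there is a Lax pair whose residue form is a nonzero multiple of $\omega$. Then there is a formal symplectic change of variables
\[
q=h(t,\hbar)+\sum_{|k|\geq1}W_k(t,\hbar)\,w^k
\]
such that the new Hamiltonian $H=\sum_{|k|\geq2}H_k(t,\hbar)w^k$ is invariant under the linear flow of $\Jss$, and all the $W_k$ and $H_k$ are $\Pi$-resurgent.
\end{theorem}

Suppose that $J$ has eigenvalues $\pm\nu_j$, with the $\nu_j$ independent over $\bZ$. In symplectic eigencoordinates, $H$ is then a series in the products $w_j^+w_j^-$. These products are conserved, and the system is solved by exponentials of integrals. This is Takei's construction of instanton-type solutions \cite{T1}, now with resurgent coefficients.

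\begin{theorem}\label{thm:jmu}
Consider the Jimbo--Miwa--Ueno equations for $\hbar\partial_x+A$, in any rank and with any number and order of poles, along any holomorphic curve in the space of times. At every equilibrium of the reduced phase space where $PGL_n$ acts freely, the hypothesis of Theorem~\ref{thm:main} holds. If $J$ is invertible there, the hypotheses of Theorem~\ref{thm:birkhoff} hold as well.
\end{theorem}

\begin{remark}
We prove endless continuability and give an upper bound for the set of singularities. We do not estimate the Borel transforms at infinity, so we do not claim Borel summability.
\end{remark}

Section~\ref{sec:res} treats nonlinear operations on resurgent series. Section~\ref{sec:spec} defines the period group and the quantum periods. Sections~\ref{sec:flow} and~\ref{sec:lin} prove the linear result that we need. Section~\ref{sec:lax} studies Lax pairs. Sections~\ref{sec:proof}, \ref{sec:bnf} and~\ref{sec:ex} prove the three theorems in turn.

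\section{Resurgent series}\label{sec:res}

\subsection{Definition}
All paths are Lipschitz. Let $\Gamma\subset\bC$ be a finitely generated subgroup with a word length, and let $\Gamma(r)$ be its ball of radius $r$. For a series $\varphi=\sum_{k\geq0}\varphi_k\hbar^k$ with coefficients in a complex Banach space, we set
\[
\hphi(\zeta)=\sum_{k\geq1}\varphi_k\frac{\zeta^{k-1}}{(k-1)!}.
\]

\begin{definition}
Suppose that $\hphi$ converges near $0$. A \emph{singularity at distance $\leq L$} is the end point of a path from $0$, of length $\leq L$, along which $\hphi$ continues up to but not including the end. We call $\varphi$ \emph{$\Gamma$-resurgent} if there is $\kappa$ such that, for every $L$, all these points lie in $\Gamma(\kappa L)$.
\end{definition}

In this case $\hphi$ continues along every path of length $\leq L$ that avoids $\Gamma(\kappa L)$ after leaving $0$. Thus it is endlessly continuable in the sense of \cite[Definition 1.1]{KS}.

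The property is preserved by enlarging $\Gamma$, by bounded linear maps, and by division by $\hbar$ when $\varphi_0=0$. A series which is both $\Gamma$-resurgent and $\Gamma'$-resurgent is $(\Gamma\cap\Gamma')$-resurgent, because the word length of a subgroup of $\Gamma$ is equivalent to the restricted word length.

\begin{lemma}\label{lem:crit}
Suppose that $\hphi$ converges. Suppose that, for some $\kappa$ and every $L$, it continues along all paths of length $\leq L$ which begin with a segment and avoid $\Gamma(\kappa(1+L))$ after leaving $0$. Then $\varphi$ is $\Gamma$-resurgent.
\end{lemma}

\begin{proof}
Suppose that a singularity at distance $\leq L$ lies outside $\Gamma(\kappa(2+L))$. The last part of the corresponding path avoids this finite set. We can replace the rest by a nearby polygon avoiding the set, without changing the continuation and adding at most $1$ to the length. This contradicts the hypothesis. Finally, there are no singularities at distance less than the radius of convergence, so $2+L$ can be replaced by a multiple of $L$.
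\end{proof}

\subsection{Nonlinear operations}
In finite dimension, the next statement is the substitution theorem of Kamimoto--Sauzin \cite{KS}. We need it for Banach spaces, so we include their argument.

\begin{proposition}\label{prop:subst}
Let $\varphi$ be $\Gamma$-resurgent, and let $\Phi$ be a germ at $\varphi_0$ of a holomorphic map between Banach spaces. Then $\Phi(\varphi)$ is $\Gamma$-resurgent.
\end{proposition}

\begin{proof}
We may assume $\varphi_0=0$ and $\Phi(0)=0$. Write $\Phi=\sum\Phi_N$, where $\Phi_N$ is $N$-linear and $\|\Phi_N\|\leq K^N$. Near $0$, the Borel transform of $\Phi(\varphi)$ is
\begin{equation}\label{eq:conv}
\sum_{N\geq1}\int\Phi_N(\hphi(\zeta_1),\dots,\hphi(\zeta_N))\,d\zeta_1\cdots d\zeta_{N-1},
\end{equation}
where $\zeta_k=s_k\zeta$, $s_k\geq0$ and $\sum s_k=1$.

The set $\cS=\{(l,\zeta)\in\bR_{\geq0}\times\bC:\zeta\in\Gamma(\kappa l)\}$ is closed and stable under addition. So the distance $\mathrm d$ to $\cS$ is subadditive. Let $\gamma:[0,L]\to\bC$ be a path as in Lemma~\ref{lem:crit}, parametrized by length. Choose $a>0$ so that $\gamma|_{[0,a]}$ is a segment well inside the disc of convergence. Put $\tilde\gamma(\tau)=(\tau,\gamma(\tau))$. Then $\tilde\gamma(\tau)\notin\cS$ for $\tau>0$, and $\mathrm d(\tilde\gamma)\geq\delta>0$ on $[a,L]$.

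Define $z_k=(l_k,\zeta_k)$ by $z_k=s_k\tilde\gamma$ on $[0,a]$, and on $[a,L]$ by
\[
\frac{dz_k}{d\tau}=b_k\,\tilde\gamma'(\tau),\qquad b_k=\frac{\mathrm d(z_k)}{\sum_j\mathrm d(z_j)}.
\]
We have $\sum z_k=\tilde\gamma$, so the denominator is at least $\delta$. The vector field is Lipschitz for the $\ell^1$ norm, with constant $2\sqrt2/\delta$. Hence $s\mapsto(z_k)$ and $s\mapsto(b_k)$ are $\ell^1$-Lipschitz, with constants independent of $N$. Also, each $\mathrm d(z_k)$ changes by a factor of at most $e^{\sqrt2L/\delta}$ on $[a,L]$.

It follows that the path $\zeta_k$ has length $O(s_k)$. So there is $\epsilon>0$, independent of $N$, such that $\zeta_k$ stays well inside the disc of convergence if $s_k\leq\epsilon$. If $s_k\geq\epsilon$, parametrize $\zeta_k$ by its length $l_k$. It agrees with $\gamma$ on $[0,\epsilon a]$, and afterwards its graph stays at a fixed positive distance from $\cS$. The $1$-Lipschitz paths of duration $\leq L$ with these two properties form a compact family, and $\hphi$ continues along each of them. In both cases, therefore, the continuation of $\hphi$ is holomorphic and bounded on a disc about $\zeta_k(\tau)$. The radius and the bound are independent of $N,s,k,\tau$.

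For $\zeta$ near $\gamma(\tau)$, integrate \eqref{eq:conv} over the chain
\[
s\longmapsto\bigl(\zeta_k+b_k(\zeta-\gamma(\tau))\bigr)_k .
\]
The result is holomorphic in $\zeta$. The chain lies in the hyperplane where the coordinates sum to $\zeta$, and its faces lie in coordinate hyperplanes. By Stokes' theorem the integral is locally independent of $\tau$. The columns of the Jacobian matrix have bounded $\ell^1$ norm, so the $N$-th term is at most $K_\gamma^N/(N-1)!$ for a constant $K_\gamma$. Thus the sum continues along $\gamma$, and Lemma~\ref{lem:crit} applies.
\end{proof}

\subsection{Series with parameters}
Let $u$ be a finite set of variables. We write $\fB$ for the Banach algebra of bounded holomorphic functions on a polydisc centred at $u=0$.

\begin{definition}\label{def:param}
A series $f\in\bC[[u,\hbar]]$ is \emph{$\Gamma$-resurgent} if $f(\hbar u,\hbar)\in\fB[[\hbar]]$ is $\Gamma$-resurgent for every polydisc. We denote the set of such series by $\cR_\Gamma(u)$.
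\end{definition}

The substitution $u\mapsto\hbar u$ will let us vary the parameters without moving the spectral curve.

\begin{corollary}\label{cor:ring}
The set $\cR_\Gamma(u)$ is a ring containing the convergent series. These rings are stable under the following operations:
\begin{enumerate}
\item differentiation in $u$;
\item substitution of $\Gamma$-resurgent series without constant term for $u$;
\item solving $f(u',u'',\hbar)=0$ for $u''$, when $f(0)=0$ and $\partial_{u''}f(0)$ is invertible.
\end{enumerate}
\end{corollary}

\begin{proof}
Convergent series have entire Borel transforms, and products are covered by Proposition~\ref{prop:subst}. For (1), apply the Cauchy estimates on a larger polydisc and divide by $\hbar$.

For (2), let $g$ be the series to be substituted, and write $g(\hbar u,\hbar)=\hbar k$. The composition map $(G,k)\mapsto G\circ k$ between spaces of bounded holomorphic maps is holomorphic where the range of $k$ is relatively compact in the domain of $G$. Take that domain large, and apply Proposition~\ref{prop:subst} with $G=f(\hbar\,\cdot\,,\hbar)$.

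For (3), put $G=\hbar^{-1}f(\hbar u,\hbar)$. Its constant term $G_0$ is an affine map with invertible $u''$-part. Take the $u''$-polydisc large. By the implicit function theorem in Banach spaces, the solution $k$ of $G(u',k(u'))=0$ is a holomorphic function of $G$ near $G_0$. Apply Proposition~\ref{prop:subst} again.
\end{proof}

\section{Spectral curves and quantum periods}\label{sec:spec}

\subsection{Setup}\label{sec:setup}
Let $C$ be a compact connected Riemann surface and $D\subset C$ a finite set. Let $x$ be a meromorphic function which is a local coordinate at every point of $C\setminus D$. The main case is $C=\bP^1$ with $\infty\in D$.

Let $A(x,u,\hbar)$ be an $n\times n$ matrix, holomorphic in a neighbourhood of $(C\setminus D)\times\{u=0,\ \hbar=0\}$. We assume that $A_0=A(x,0,0)$ is meromorphic on $C$ and has distinct eigenvalues at a generic point. A \emph{turning point} of $A_0$ is a point of $C\setminus D$ where two eigenvalues coincide.

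Let $Z$ be the union of $D$ and the turning points. If there is no turning point, we add an arbitrary point, so that always $Z\neq D$. Put $U=C\setminus Z$. The eigenvalues define an unramified covering $\Sigma\to U$ of degree $n$ and a function $\lambda$ on $\Sigma$. For a function or form $\alpha$ on $\Sigma$, we write $\alpha_p$ for its expression on a local sheet $p$.

Let $\rho(y)$ be the distance, for the flat metric $|dx|$, from $y\in U$ to the set $\{z\in Z:x(z)\neq\infty\}$. The disc of radius $\rho(y)$ about $x(y)$ lifts to a coordinate disc in $U$. If $w$ is a local coordinate at $z\in Z$, then $|dx|/\rho$ is comparable to $|dw|/|w|$ near $z$. Hence $|dx|/\rho$ is a complete metric on $U$. For two sheets over $y$ we set
\[
m_y(p,p')=\rho(y)\,|\lambda_p(y)-\lambda_{p'}(y)|.
\]

\subsection{The period group}
Choose small disjoint closed discs $\Delta_z$ about the points $z\in Z$. On each sheet over $\Delta_z\setminus\{z\}$ there is a Puiseux expansion $\lambda\,dx=\sum_a c_aw^a\,dw/w$. Two points in the same fibre over $\Delta_z\setminus\{z\}$ are \emph{linked} if their terms with $a\leq0$ agree. If $z\notin D$, all the points of a fibre are linked.

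Let $\hSig$ be the space obtained from $\Sigma$ by identifying linked points. It has the homotopy type of a finite complex. A \emph{broken path} is a path in $\Sigma$ with finitely many jumps between linked points. It defines a continuous path in $\hSig$.

Let $f$ be a smooth function on $\Sigma$ which equals $\sum_{a>0}c_aw^a/a$ over each $\Delta_z$ and is supported over slightly larger discs. The closed form
\[
\hlam=\lambda\,dx-df
\]
agrees on linked sheets, so it has local primitives on $\hSig$.

\begin{definition}
The \emph{period group} is
\[
\Pi=\Bigl\{\int_b\hlam: b\in H_1(\hSig;\bZ)\Bigr\}.
\]
For a finite set $Y\subset U$, take the discs so small that $f$ vanishes over a neighbourhood of $Y$. We denote by $\Gamma_Y$ the group of integrals $\int_b\hlam$, where $b$ is a $1$-chain in $\hSig$ whose boundary lies over $Y$ and has degree zero over each point of $Y$.
\end{definition}

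These groups are finitely generated and do not change when the discs shrink. We have $\Pi\subset\Gamma_Y$.

We also fix smooth closed forms $\alpha_1,\dots,\alpha_r$ on $\Sigma$ with the following properties. They agree on linked sheets, they are constant multiples of $d\arg w$ on each component over $\Delta_z\setminus\{z\}$, and they represent a basis of $H^1(\hSig;\bZ)$. To obtain them, form $\hSig$ with slightly larger discs and represent each class by a map to the circle. Deform the map to be linear in $\arg w$ on each end. Then smooth its pull-back to $\Sigma$ away from the $\Delta_z$.

\begin{lemma}\label{lem:est}
There are constants $K\geq1$ and $m_0>0$ such that the following hold for all sheets $p,p'$ over any $y\in U$.
\begin{enumerate}
\item Let $\alpha$ be $\lambda\,dx$ or one of the $\alpha_j$. On the disc of radius $\rho(y)/2$ about $y$,
\[
\rho(y)\,|\alpha_p-\alpha_{p'}|+\rho(y)^2\,|\nabla(\alpha_p-\alpha_{p'})|\leq K\,m_y(p,p'),
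\]
where norms and derivatives refer to the coordinate $x$.
\item If $0<m_y(p,p')\leq m_0$, then $p$ and $p'$ are linked, and $|f_p(y)-f_{p'}(y)|\leq K\,m_y(p,p')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\neq p'$. On a compact subset of $U$, the function $m_y(p,p')$ is bounded below, and both statements are clear.

Near $z\in Z$, let $a$ be the leading exponent of $(\lambda_p-\lambda_{p'})dx$. Then $m_y(p,p')$ is comparable to $|w|^a$, and $|w|$ varies by a bounded factor on the disc in (1). This gives (1) for $\lambda\,dx$. If $a\leq0$, then $m_y(p,p')$ is bounded below, while $\rho|\alpha_j|$ and $\rho^2|\nabla\alpha_j|$ are bounded. If $a>0$, the sheets are linked, each $\alpha_j$ agrees on them, and $f_p-f_{p'}=O(|w|^a)$.
\end{proof}

\subsection{Formal diagonalization}
Holomorphic line bundles on open Riemann surfaces are trivial. So we can choose a nowhere vanishing holomorphic eigenvector $\psi^0$ of $A_0$ on $\Sigma$. There are unique series $\psi=\psi^0+\cdots$ and $\Lambda=\lambda+\cdots$ in $(u,\hbar)$, with coefficients holomorphic on $\Sigma$, such that
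\[
\hbar\partial_x\psi+A\psi=\Lambda\psi,\qquad \psi-\psi^0\in\operatorname{im}(A_0-\lambda).
\]
They are found degree by degree.

Locally on $U$, let $\Psi$ be the matrix with columns $\psi_1,\dots,\psi_n$, and let $e_{ij}$ be the matrix units. The matrices $P_i=\Psi e_{ii}\Psi^{-1}$ define a formal projector $P$ on $\Sigma$. At $\hbar=0$ it is an eigenprojector of $A$.

\begin{definition}
The \emph{quantum period} of a cycle $c$ in $\Sigma$ is
\[
a_c=\frac1{2\pi\sqrt{-1}}\oint_c\Lambda\,dx\in\bC[[u,\hbar]].
\]
\end{definition}

\begin{lemma}\label{lem:var}
For any parameter $u_j$,
\[
\partial_{u_j}a_c=\frac1{2\pi\sqrt{-1}}\oint_c\tr(P\,\partial_{u_j}A)\,dx.
\]
\end{lemma}

\begin{proof}
Differentiate $\diag(\Lambda_i)=\Psi^{-1}A\Psi+\hbar\Psi^{-1}\partial_x\Psi$ and take the diagonal part. This gives
\[
\partial_{u_j}\Lambda_i=\tr(P_i\,\partial_{u_j}A)+\hbar\,\partial_x(\Psi^{-1}\partial_{u_j}\Psi)_{ii}.
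\]
The last term is the derivative of a single-valued function on $\Sigma$.
\end{proof}

Now replace $u$ by $\hbar u$, so that all coefficients take values in $\fB$. On the universal cover $\widetilde U$, in the frame $\psi^0_1,\dots,\psi^0_n$, our operator becomes
\begin{equation}\label{eq:frame}
\hbar\partial_x+\diag(\lambda_i)-\hbar R(x,\hbar).
\end{equation}
On each compact subset of $\widetilde U$, the series $R$ converges uniformly for small $\hbar$.

For nearby points $y,y'\in U$, integrate along the segment and set
\[
S_i=\int_y^{y'}\lambda_i\,dx,\qquad
T_i=\Psi(y')\,e_{ii}\,\Psi(y)^{-1}\exp\Bigl(-\frac1\hbar\int_y^{y'}(\Lambda_i-\lambda_i)\,dx\Bigr).
\]
Then $T_i$ is a power series in $\hbar$. The sum $\sum_ie^{-S_i/\hbar}T_i$ is the formal WKB fundamental solution which equals $1$ at $y'=y$.

\begin{lemma}\label{lem:gevrey}
The coefficient of $\hbar^k$ in $T_i$ is bounded by $K_0^{k+1}k!$, with $K_0$ locally uniform in $y,y'$.
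\end{lemma}

\begin{proof}
This is the classical estimate with Nagumo norms. In the frame \eqref{eq:frame}, write $\psi_1=(1,v)$. Then $v=\hbar\Phi(x,\hbar,v,\partial_xv)$, where $\Phi$ is the sum of a quadratic polynomial in $v$ and a linear term in $\partial_xv$, with convergent coefficients.

On a small disc let $\|g\|_k=\sup|g|\,\delta^k$, where $\delta\leq 1$ is the distance to the boundary. We have $\|\partial_xg\|_{k+1}\leq e(k+1)\|g\|_k$. Hence $\sum\|v_k\|_k\hbar^k/k!$ is majorized by the convergent solution $b=O(\hbar)$ of
\[
b=K'\hbar(1+b)^2/(1-K'\hbar)
\]
for some $K'$. Factorial bounds are preserved by products, inverses and exponentials.
\end{proof}

\section{Moving labelled paths}\label{sec:flow}
Fix $y\in U$ and a point $y'$ in the disc of radius $\rho(y)/2$ about $y$. Take the discs $\Delta_z$ so small that $f$ vanishes over $y$ and $y'$. Let $\beta_0$ be the segment from $y$ to $y'$.

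\subsection{The action}
A \emph{labelled path} consists of a path $\beta:[0,1]\to U$ from $y$ to $y'$ and a step function $\sigma:[0,1]\to\{1,\dots,n\}$. The sheets are numbered over $y$ and transported along $\beta$. For a form $\alpha$ on $\Sigma$ we set
\[
I_\alpha(\beta,\sigma)=\int_0^1\alpha_{\sigma(s)}(\beta'(s))\,ds,\qquad S=I_{\lambda dx}.
\]

Let $\Crit(\varrho)$ be the set of numbers $\int_b\hlam$, where $b$ is a broken path from a point over $y$ to a point over $y'$ such that $|\int_b\alpha_j|\leq\varrho$ for all $j$. Two broken paths with the same ends differ by a cycle, and the $\alpha_j$ bound its word length modulo torsion. Hence there is $\kappa$ such that, for all $i$ and $\varrho$,
\begin{equation}\label{eq:crit}
\Crit(\varrho)\subset S_i+\Gamma_{\{y,y'\}}(\kappa(1+\varrho)).
\end{equation}

Our goal is to push the values of $S$ away from a moving point, for all $\sigma$ at once. The only obstacle will be a finite set of the form $\Crit(\varrho)$.

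\subsection{A gradient}
Put $c_0=1/(100K)$. We call $\beta$ \emph{$M$-slow} if $|\beta'|\leq c_0M\rho(\beta)$ almost everywhere.

Let $M\geq2$ be an integer, and let $\beta$ be $M$-slow. For $1\leq k\leq M-1$, set
\[
I_k=\Bigl[\frac{k-1}M,\frac{k+1}M\Bigr],\qquad y_k=\beta(k/M),\qquad\rho_k=\rho(y_k).
\]
Since $\rho$ is $1$-Lipschitz, on $I_k$ we have
\begin{equation}\label{eq:window}
\rho_k/2\leq\rho(\beta)\leq2\rho_k,\qquad|\beta'|\leq2c_0M\rho_k,\qquad|\beta-y_k|\leq2c_0\rho_k.
\end{equation}

Write $\langle\,\cdot\,\rangle$ for the mean over $I_k$. Define
\[
h_k(s)=\rho_k\lambda_{\sigma(s)}(y_k),\qquad g_k=\bigl\langle|h_k-\langle h_k\rangle|\bigr\rangle,\qquad G=\sum_kg_k.
\]
Choose a sheet $p_k$ which gives a value of $h_k$ closest to $\langle h_k\rangle$. Then
\begin{equation}\label{eq:major}
\bigl\langle m_{y_k}(\sigma,p_k)\bigr\rangle\leq2g_k.
\end{equation}

Given $\epsilon>0$, define on $I_k$
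\[
\theta_k=\frac{\overline{h_k-\langle h_k\rangle}}{|h_k-\langle h_k\rangle|+\epsilon},\qquad
\xi_k(s)=\frac{M\rho_k}2\int_{(k-1)/M}^s(\theta_k-\langle\theta_k\rangle).
\]
The function $\xi_k$ vanishes at both ends of $I_k$, and we extend it by zero. It satisfies $|\xi_k|\leq2\rho_k$ and $|\xi_k'|\leq M\rho_k$. We regard $\xi=\sum_k\xi_k$ as a variation of $\beta$, with $\sigma$ fixed.

\begin{lemma}\label{lem:grad}
We have $|dS(\xi)-G|\leq G/4+M\epsilon$. Moreover, $|dI_{\alpha_j}(\nu\xi)|\leq8K|\nu|G$ for all $\nu\in\bC$.
\end{lemma}

\begin{proof}
Let $\alpha$ be $\lambda\,dx$ or $\alpha_j$. Since $\alpha_{p_k}$ is closed, we may subtract it when computing the variation along $\xi_k$:
\[
dI_\alpha(\nu\xi_k)=\int_{I_k}\Bigl(\bigl(\nabla_{\nu\xi_k}(\alpha_\sigma-\alpha_{p_k})\bigr)(\beta')+(\alpha_\sigma-\alpha_{p_k})(\nu\xi_k')\Bigr)ds.
\]
By Lemma~\ref{lem:est}(1), \eqref{eq:window} and \eqref{eq:major}, this is at most $8K|\nu|g_k$ in absolute value.

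Now take $\alpha=\lambda\,dx$ and $\nu=1$. Drop the first term, and evaluate $\lambda_\sigma-\lambda_{p_k}$ at $y_k$ in the second. By the same estimates, the error is at most $24Kc_0g_k\leq g_k/4$. What remains is
\[
\bigl\langle h_k(\theta_k-\langle\theta_k\rangle)\bigr\rangle=\bigl\langle(h_k-\langle h_k\rangle)\theta_k\bigr\rangle\in[g_k-\epsilon,\,g_k].
\]
Summing over $k$ gives both claims.
\end{proof}

\begin{lemma}\label{lem:loj}
There are $g_*,K_1>0$, independent of $M$, $\beta$ and $\sigma$, with the following property. If $G\leq g_*$, there is a broken path $b$ over $\beta$ such that
\[
\Bigl|S-\int_b\hlam\Bigr|\leq K_1G,\qquad\Bigl|I_{\alpha_j}-\int_b\alpha_j\Bigr|\leq K_1G\quad\text{for all }j.
\]
\end{lemma}

\begin{proof}
Let $\bar\sigma$ be $p_k$ on the first half of $I_k$, and $p_{M-1}$ on the second half of $I_{M-1}$. By Lemma~\ref{lem:est}(1), \eqref{eq:window} and \eqref{eq:major}, replacing $\sigma$ by $\bar\sigma$ changes $S$ and $I_{\alpha_j}$ by $O(G)$.

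The label $\bar\sigma$ jumps from $p_k$ to $p_{k+1}$ at $y_k$. Averaging the triangle inequality over $I_k\cap I_{k+1}$ gives
\[
m_{y_k}(p_k,p_{k+1})\leq4g_k+8Kg_{k+1}.
\]
If $G$ is small, Lemma~\ref{lem:est}(2) shows that every jump is between linked points. So $(\beta,\bar\sigma)$ is a broken path $b$. The difference between $S(\beta,\bar\sigma)$ and $\int_b\hlam$ is, up to sign, the sum of the jumps of $f$. It is $O(G)$ by the same lemma.
\end{proof}

\subsection{The flow}

\begin{proposition}\label{prop:flow}
There is a constant $K_2$ with the following property. Let $\gamma:[0,L]\to\bC$ be parametrized by length, and let $\delta>0$. Suppose that $\gamma$ stays at distance $\geq\delta$ from $\Crit(K_2(1+L))$, and that $|S(\beta_0,\sigma)-\gamma(0)|\geq\delta$ for all $\sigma$. Then there are deformations $\beta^\sigma_\tau$, $0\leq\tau\leq L$, of $\beta_0$ with fixed ends, and a constant $K_\gamma$, such that:
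\begin{enumerate}
\item $|S(\beta_\tau^\sigma,\sigma)-\gamma(\tau)|\geq\delta/4$ and $|\partial_\tau S(\beta_\tau^\sigma,\sigma)|\leq1$;
\item the lifts of all the $\beta_\tau^\sigma$ stay in one compact subset of $\widetilde U$;
\item $\beta_\tau^\sigma(s)$ is $K_\gamma$-Lipschitz in $(\tau,s,\sigma)$, where the distance between $\sigma$ and $\tilde\sigma$ is the measure of $\{\sigma\neq\tilde\sigma\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $g_0=\min\{g_*,\,1/K_1,\,\delta/(3K_1)\}$. Let $\chi:\bR_{\geq0}\to[0,1]$ be Lipschitz, equal to $1$ on $[0,\delta/4]$ and to $0$ on $[\delta/2,\infty)$. For given $M$, take $\epsilon=g_0/(4M)$ and consider the equation
\begin{equation}\label{eq:flow}
\partial_\tau\beta=\nu\xi,\qquad
\nu=\chi(|S-\gamma(\tau)|)\,\gamma'(\tau)\,\frac{\overline{dS(\xi)}}{\max\{|dS(\xi)|,\,g_0/2\}^2}.
\end{equation}
For fixed $\sigma$, the right-hand side is measurable in $\tau$ and locally Lipschitz in $\beta$, in the Banach space of Lipschitz paths.

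\emph{Existence.} We have $|\nu|\leq2/g_0$. As long as $\beta$ is $M$-slow, this gives
\[
|\partial_\tau\beta|\leq16\rho(\beta)/g_0,\qquad|\partial_\tau\beta'|\leq8M\rho(\beta)/g_0.
\]
Hence a solution starting from an $(M/2)$-slow path exists and remains $M$-slow for a time $\tau_0>0$ which is independent of $M$ and $\sigma$.

Start with any $M$ for which $\beta_0$ is $(M/2)$-slow, and double $M$ after each interval of length $\tau_0$. We reach time $L$ in finitely many steps. All the paths have bounded length for the complete metric $|dx|/\rho$. This proves (2), and also (3) for the variables $\tau$ and $s$.

\emph{The homology stays bounded.} If $G\geq g_0$, then $|dS(\xi)|\geq G/2$ by Lemma~\ref{lem:grad}. So $|\nu|G\leq2$, whether or not $G\geq g_0$. By the same lemma, $|\partial_\tau I_{\alpha_j}|\leq16K$. This bound involves neither $\delta$ nor $M$. We can therefore choose $K_2$, independently of $\gamma$ and $\delta$, so that $|I_{\alpha_j}|+1\leq K_2(1+L)$ along the flow.

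\emph{The action.} Suppose that $|S-\gamma(\tau)|\leq\delta/2$. If $G<g_0$, Lemma~\ref{lem:loj} puts $S$ within $\delta/3$ of $\Crit(K_2(1+L))$, contrary to the hypothesis on $\gamma$. So $G\geq g_0$ and $|dS(\xi)|\geq g_0/2$. It follows that, at almost all times,
\[
\partial_\tau S=\chi(|S-\gamma|)\,\gamma'.
\]
Thus $S-\gamma$ is constant whenever $|S-\gamma|\leq\delta/4$. This proves (1).

\emph{Dependence on $\sigma$.} Give the paths $\beta$ the $W^{1,1}$ norm. For the finitely many values of $M$ used, the functions $h_k$, $\theta_k$ and $\xi'$ are bounded, and they are locally Lipschitz functions of $(\beta,\sigma)$ with values in $L^1$. The constants are uniform by (2). The numbers $S$ and $dS(\xi)$ are integrals of products of functions with these two properties. Hence $\nu\xi$ is uniformly locally Lipschitz in $(\beta,\sigma)$, with values in $W^{1,1}$. Gronwall's inequality gives the remaining part of (3).
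\end{proof}

\section{Resurgence of quantum periods}\label{sec:lin}

\subsection{WKB solutions}

\begin{proposition}\label{prop:wkb}
If $y'\neq y$ is close enough to $y$, then each $T_i$ is $\Gamma_{\{y,y'\}}$-resurgent. The required closeness is uniform for $y$ in a compact subset of $U$.
\end{proposition}

\begin{proof}
We work in the frame \eqref{eq:frame}. Parallel transport from $y$ to $y'$ is
\begin{equation}\label{eq:dyson}
T=\sum_{N\geq0}\ \sum_{i_0,\dots,i_N}e_{i_Ni_0}\int e^{-S/\hbar}\prod_{k=1}^NR_{i_ki_{k-1}}(x_k,\hbar)\,dx_1\cdots dx_N.
\end{equation}
Here $x_k=\beta_0(s_k)$ with $0\leq s_1\leq\dots\leq s_N\leq1$, and
\[
S=\sum_{k=0}^N\int_{x_k}^{x_{k+1}}\lambda_{i_k}\,dx,\qquad x_0=y,\quad x_{N+1}=y'.
\]
This is a holomorphic function on $\widetilde U^N$. Let $\sigma_s$ be the step function with successive values $i_0,\dots,i_N$ and steps at $s_1,\dots,s_N$. For any $\beta$ homotopic to $\beta_0$, the value of $S$ at $(\beta(s_k))_k$ is $S(\beta,\sigma_s)$.

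\emph{The Borel transform of $T$.} Put $k_0(\zeta)=1/\zeta$, and for $m\geq1$ put
\[
k_m(\zeta)=\frac{\zeta^{m-1}}{(m-1)!}\Bigl(\log\zeta-\sum_{j=1}^{m-1}\frac1j\Bigr),\qquad k_{-m}=\partial_\zeta^mk_0.
\]
Then $\partial_\zeta k_m=k_{m-1}$ for all $m\in\bZ$. For a Laurent series $r=\sum r_m\hbar^m$, write $r[\zeta]=\sum r_mk_m(\zeta)$. If $r$ converges, then $r[\zeta]$ converges on the Riemann surface of $\log\zeta$.

Define $\cK(\zeta)$ by replacing each integrand $e^{-S/\hbar}r$ in \eqref{eq:dyson} by $r[\zeta-S]$. This makes sense near a fixed small $\zeta_0\neq0$, provided that $y'$ is close to $y$. We claim that
\begin{equation}\label{eq:local}
\cK(\zeta)=\sum_iT_i[\zeta-S_i].
\end{equation}
The right-hand side converges by Lemma~\ref{lem:gevrey}, and both sides are holomorphic in $y'$. The derivative $\partial_{y'}$ acts on $r[\zeta-S]$ by the same rule as on $e^{-S/\hbar}r$. So the Taylor coefficients of the two sides at $y'=y$ are obtained by applying $[\zeta]$ to those of $T$ and of $\sum e^{-S_i/\hbar}T_i$. The latter agree, since they come from the same initial value problem. This proves \eqref{eq:local}.

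For $y'\neq y$ close to $y$, the $S_i$ are distinct. By \eqref{eq:local}, a small turn around $S_i$ changes $\cK$ by
\begin{equation}\label{eq:variation}
2\pi\sqrt{-1}\;\widehat{T_i}(\zeta-S_i).
\end{equation}

\emph{Continuation of $\cK$.} Let $\gamma$ be a path of length $L$, starting near $\zeta_0$ and avoiding $\Crit(K_2(1+L))$. Apply Proposition~\ref{prop:flow} with a small $\delta$. In each term of $\cK$, replace the chain of integration by
\[
\Phi_\tau(s)=\bigl(\beta_\tau^{\sigma_s}(s_1),\dots,\beta_\tau^{\sigma_s}(s_N)\bigr)\in\widetilde U^N.
\]
By part (1) of that proposition, the new integral is holomorphic for $|\zeta-\gamma(\tau)|<\delta/8$. By the same part, the branch of $\log(\zeta-S)$ obtained by continuity in $\tau$ stays in a bounded set independent of $N$.

The map $\Phi_\tau(s)$ is Lipschitz in $(\tau,s)$. It sends the faces of the simplex into the complex hypersurfaces $x_k=x_{k+1}$, $0\leq k\leq N$. A holomorphic $N$-form is closed and vanishes on these hypersurfaces. By Stokes' theorem, the integrals for nearby values of $\tau$ agree.

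It remains to sum over $N$. By part (2), the coefficient of $\hbar^m$ in the product in \eqref{eq:dyson} is at most $K_3^{N+m}$ on the chain, for some $K_3$. So the integrand is $O(K_3^N)$. The measure of $\{\sigma_s\neq\sigma_{\tilde s}\}$ is at most $\sum|s_k-\tilde s_k|$. By part (3), the entries of the Jacobian matrix of $\Phi_\tau$ are therefore at most $2K_\gamma$. Hadamard's inequality bounds its determinant by $(2K_\gamma)^NN^{N/2}$. Hence the series is dominated by a multiple of
\[
\sum_Nn^{N+1}\,\frac{(2K_3K_\gamma)^N\,N^{N/2}}{N!}<\infty.
\]
Thus $\cK$ continues along $\gamma$.

\emph{Conclusion.} Put $\Gamma=\Gamma_{\{y,y'\}}$. Let $\gamma$ be a path from $0$ as in Lemma~\ref{lem:crit}, with $\kappa$ large. Join a point near $\zeta_0$ to a point of $S_i+\gamma$ close to $S_i$, by a short path. Then follow $S_i+\gamma$, either directly or after a small turn around $S_i$. The added pieces have bounded length, and can be chosen to miss the countable set $S_i+\Gamma$.

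By \eqref{eq:crit}, $\cK$ continues along both paths. By \eqref{eq:variation}, the difference of the two continuations gives a continuation of $\widehat{T_i}$ along $\gamma$. Lemma~\ref{lem:crit} completes the proof.
\end{proof}

\begin{remark}
Taking products of the $T_i$, we see that WKB solutions normalized at a point of $U$ are resurgent. For such solutions, and for generically distinct characteristic roots, this is the first conjecture of \cite[\S16.2]{Ku}. For earlier results, see \cite{S1,S2} on transport matrices, \cite{N2} on Schr\"odinger equations, and \cite{Ne} on summability for a class of higher order equations. What matters below is the uniformity in $u$.
\end{remark}

\subsection{Periods}

\begin{theorem}\label{thm:periods}
Let $c$ be a cycle in $\Sigma$, and let $X$ be a holomorphic matrix on $C\setminus D$. Then $a_c$ and $\oint_c\tr(PX)\,dx$ belong to $\cR_\Pi(u)$.
\end{theorem}

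\begin{proof}
The second series is a derivative of a quantum period of $A+u_0X$, with a new parameter $u_0$. By Lemma~\ref{lem:var} and Corollary~\ref{cor:ring}, it is enough to treat $a_c$. We may assume that $c$ is a loop.

Fix a polydisc. Deform $c$ into a lift of a polygon in $U$ with short sides and distinct vertices. Let $Y$ be the set of vertices. The trace of the product of the corresponding matrices $T_i$ is
\[
\exp\Bigl(-\frac1\hbar\oint_c(\Lambda-\lambda)\,dx\Bigr).
\]
Its constant term is an exponential in $\fB$, so it has a holomorphic logarithm nearby. By Propositions~\ref{prop:wkb} and~\ref{prop:subst}, $a_c(\hbar u,\hbar)$ is $\Gamma_Y$-resurgent. It is also $\Gamma_{Y'}$-resurgent for every $Y'$ near $Y$. It therefore suffices to find $Y'$ with $\Gamma_Y\cap\Gamma_{Y'}\subset\Pi$.

As $Y'$ moves, the elements $\int_b\hlam$ of $\Gamma_{Y'}$ form countably many holomorphic functions of $Y'$. Choose $Y'$ so that no nonconstant one takes its value in the countable set $\Gamma_Y$.

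Suppose now that $\int_b\hlam$ is constant. Let $\sum n_p\,p$ be the part of $\partial b$ over one vertex. Then $\sum n_p=0$ and $\sum n_p\lambda_p\equiv0$. Drag this vertex into $\Delta_z$ for some $z\in Z\setminus D$, extending $b$ along the way. There we have $\sum n_pf_p=\int_z\sum n_p\lambda_p\,dx=0$, so $\int_b\hlam$ is unchanged. All the sheets over $\Delta_z$ are linked, so this part of the boundary disappears in $\hSig$. After doing this for every vertex, $b$ is a cycle. Hence $\int_b\hlam\in\Pi$.
\end{proof}

\section{Lax pairs}\label{sec:lax}

\subsection{Definition}
We return to \eqref{eq:ode} and \eqref{eq:diff}. They define, respectively, the derivation and the substitution
\[
\cD=\hbar\partial_t+F\cdot\partial_q,\qquad(\cT g)(q,t,\hbar)=g(q+F,\,t+\hbar,\,\hbar).
\]

\begin{definition}
Let $A$ be as in Section~\ref{sec:setup}, with $u=(q,t)$. Let $B$ be another matrix, holomorphic near $(C\setminus D)\times\{0\}$. We call $(A,B)$ a \emph{Lax pair} for \eqref{eq:ode} if
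\begin{equation}\label{eq:lax}
\cD A=\hbar\partial_xB+[A,B].
\end{equation}
We call it a Lax pair for \eqref{eq:diff} if $B$ is invertible and
\begin{equation}\label{eq:dlax}
\hbar\partial_xB+(\cT A)B=BA.
\end{equation}
\end{definition}

The first equation says that $\hbar\partial_x+A$ commutes with $\cD+B$. The second says that $B$ transforms $\hbar\partial_x+A$ into $\hbar\partial_x+\cT A$. The poles of $A$ and $B$ may move with the parameters.

Put $B_0=B(x,0,0,0)$. In both cases $[A_0,B_0]=0$. Let
\[
\cC=\operatorname{coker}\bigl(\ad A_0:\operatorname{Mat}_n(\cO)\to\operatorname{Mat}_n(\cO)\bigr),
\]
a coherent sheaf on $C\setminus D$. For $v\in\bC^d$, let $\ell(v)=\partial_vA(x,0,0,0)$ be the derivative of $A$ in $q$ along $v$. Let $\ell_z(v)$ be its class in the stalk $\cC_z$.

\begin{definition}
The Lax pair is \emph{faithful} if, for every nonzero $v\in V_1$, there is $z\in C\setminus D$ with $\ell_z(v)\neq0$.
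\end{definition}

\subsection{Linearization}

\begin{lemma}\label{lem:lin}
Let $v\in V_1$. If a power of $\ad B_0$ annihilates $\ell_z(v)$, then $\ell_z(v)=0$.
\end{lemma}

\begin{proof}
Differentiate \eqref{eq:lax} or \eqref{eq:dlax} along $v$ at the origin. In $\cC_z$ we obtain, respectively,
\begin{equation}\label{eq:inter}
\ell_z(Jv)=[\ell_z(v),B_0],\qquad\ell_z(Jv)=[B_0,\ell_z(v)]\,B_0^{-1}.
\end{equation}
So $\ell_z(J^kv)=0$ for some $k$. The kernel of $\ell_z$ in $V_1$ is stable under $J$, hence under $J^{-1}$.
\end{proof}

If $z$ is not a turning point, then $\ad B_0$ acts by zero on $\cC_z$. Hence, for $v\in V_1$, the section of $\cC$ defined by $\ell(v)$ is supported at the turning points. In particular, $\ell_z(v)$ always lies in the torsion submodule of $\cC_z$, which is finite-dimensional.

For an eigenvalue $\mu$ of $B_0(z)$, let $E_\mu(x)$ be the Riesz projector of $B_0(x)$ for the eigenvalues near $\mu$. It is holomorphic near $z$ and commutes with $A_0$ and $B_0$. Put $\Bss=\sum_\mu\mu E_\mu$.

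\begin{lemma}\label{lem:ss}
On the torsion submodule of $\cC_z$, the operator $\ad\Bss$ is the semisimple part of $\ad B_0$.
\end{lemma}

\begin{proof}
The decomposition $Y=\sum E_\mu YE_{\mu'}$ diagonalizes $\ad\Bss$. The matrix $B_0-\Bss$ commutes with $\Bss$ and is nilpotent at $z$. Its high powers vanish to high order at $z$. So $\ad(B_0-\Bss)$ is nilpotent on the torsion submodule.
\end{proof}

\subsection{The residue form}
For $v\in V_1$ the class $\ell_z(v)$ is torsion. So we can write $\ell(v)=[A_0,X_v]$, with $X_v$ meromorphic at $z$.

\begin{definition}\label{def:omega}
The \emph{residue form} on $V_1$ is
\[
\Omega(v,v')=\sum_{z\in C\setminus D}\Res_z\tr\bigl(X_v\,\ell(v')\bigr)\,dx.
\]
\end{definition}

The trace does not change if we add to $X_v$ a matrix commuting with $A_0$, because $\ell(v')$ is a commutator with $A_0$. So $\Omega$ is well defined, and it is skew-symmetric. The residue at $z$ depends on $v$ only through $\ell_z(v)$. In particular, \emph{if $\Omega$ is nondegenerate, the Lax pair is faithful}.

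\subsection{Time evolution}

\begin{lemma}\label{lem:time}
For \eqref{eq:ode}, we have $\cD P+[B,P]=0$, and $\cD a_c=0$ for every cycle $c$. For \eqref{eq:diff}, we have $(\cT P)B=BP$.
\end{lemma}

\begin{proof}
In the first case put $\widetilde B=\Psi^{-1}(B\Psi+\cD\Psi)$. Then \eqref{eq:lax} becomes
\[
(\hbar\partial_x+\Lambda_i-\Lambda_j)\widetilde B_{ij}=\delta_{ij}\,\cD\Lambda_i.
\]
For $i\neq j$, the term of lowest degree in $\widetilde B_{ij}$ is annihilated by $\lambda_i-\lambda_j$. So $\widetilde B$ is diagonal, which gives the equation for $P$. The $\widetilde B_{ii}$ form a single-valued function on $\Sigma$, so $\cD\Lambda\,dx$ is exact.

In the second case, the same argument shows that $(\cT\Psi)^{-1}B\Psi$ is diagonal.
\end{proof}

\section{The proof of the main theorem}\label{sec:proof}

\subsection{Equations for the slow manifold}
Let $z$ be a turning point of $A_0$, and let $\mu$ be an eigenvalue of $B_0(z)$. On a punctured disc about $z$, the matrix $E_\mu$ is the sum of the eigenprojectors of $A_0$ over a set of sheets. This set is invariant under monodromy. Let $P_{z,\mu}$ be the sum of the $P_i$ over the same set. Its coefficients are holomorphic on the punctured disc, and its constant term is $E_\mu$.

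The lifts of a small circle about $z$ to these sheets form a cycle $c_{z,\mu}$. By Theorem~\ref{thm:periods},
\begin{equation}\label{eq:moments}
\Phi_{z,\mu,X}=\Res_z\tr(P_{z,\mu}X)\,dx\ \in\ \cR_\Pi(q,t)
\end{equation}
for every matrix $X$ of polynomials in $x$. These series have no constant term.

\begin{lemma}\label{lem:reg}
The restriction of $P_{z,\mu}$ to the slow manifold has coefficients holomorphic at $z$. Hence all the series \eqref{eq:moments} vanish on the slow manifold.
\end{lemma}

\begin{proof}
The operator $\cD$, or $\cT-1$, descends to the ring $\bC[[q',t,\hbar]]$ of the slow manifold. Modulo terms of degree two, it sends $\hbar$ to $0$, $t$ to $\hbar$, and $q'$ to $Jq'$ plus a combination of $t$ and $\hbar$. Since $J$ is nilpotent on $V_0$, it induces a nilpotent operator $\cN$ in each degree.

Expand the restriction of $P_{z,\mu}$ by degree as $\sum P^{(k)}$, where $P^{(0)}=E:=E_\mu$. Suppose that $P^{(j)}$ is holomorphic at $z$ for $j<k$.

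From $P_{z,\mu}^2=P_{z,\mu}$ we see that $P^{(k)}-EP^{(k)}-P^{(k)}E$ is holomorphic. So the two diagonal blocks of $P^{(k)}$ with respect to $E$ are holomorphic.

By Lemma~\ref{lem:time}, the matrix
\[
[B_0,P^{(k)}]+\cN P^{(k)},\qquad\text{respectively}\qquad[B_0,P^{(k)}]-(\cN P^{(k)})B_0,
\]
is holomorphic. The two blocks of $B_0(z)$ have disjoint spectra. So $\ad B_0$ has a holomorphic inverse on the off-diagonal blocks. The other operator is nilpotent and commutes with $\ad B_0$. Hence the off-diagonal blocks of $P^{(k)}$ are holomorphic too.
\end{proof}

\subsection{Independence of the equations}

\begin{lemma}\label{lem:jac}
Suppose that the Lax pair is faithful. If $v\in V_1$ and $\partial_v\Phi_{z,\mu,X}(0)=0$ for all $z,\mu,X$, then $v=0$.
\end{lemma}

\begin{proof}
The hypothesis says that $Y=\partial_vP_{z,\mu}(0)$ has no polar part at $z$. At $\hbar=0$ we have $[A,P_{z,\mu}]=0$. Differentiating gives
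\[
[\ell(v),E_\mu]=-[A_0,Y].
\]
So $\ad E_\mu$ annihilates $\ell_z(v)$ for every $\mu$, and hence so does $\ad\Bss$. By Lemma~\ref{lem:ss}, a power of $\ad B_0$ annihilates $\ell_z(v)$. By Lemma~\ref{lem:lin}, $\ell_z(v)=0$ at every turning point, and therefore at every point of $C\setminus D$. Faithfulness gives $v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:jac}, we can select $\dim V_1$ of the series \eqref{eq:moments} to form a vector $\Phi$ with $\partial_{q''}\Phi(0)$ invertible. By Lemma~\ref{lem:reg},
\[
\Phi\bigl(q',h(q',t,\hbar),t,\hbar\bigr)=0.
\]
This equation has a unique formal solution without constant term. By Corollary~\ref{cor:ring}(3), the components of $h$ belong to $\cR_\Pi(q',t)$.
\end{proof}

\section{Birkhoff normal form}\label{sec:bnf}
We now assume the hypotheses of Theorem~\ref{thm:birkhoff}. The usual reduction to normal form solves a differential equation in $t$ at each step, and it is not clear that this preserves resurgence. We normalize a first integral instead, which needs only algebraic operations.

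\subsection{A resurgent first integral}
Put
\[
a=\sum_{z,\mu}\mu\,a_{c_{z,\mu}}.
\]
By Theorem~\ref{thm:periods} and Lemma~\ref{lem:time}, we have $a\in\cR_\Pi(q,t)$ and $\cD a=0$.

\begin{lemma}\label{lem:hess}
The quadratic part of $a(q,0,0)$ is $Q(v)=-\frac12\Omega(\Jss v,v)$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:var},
\[
\partial_va=\sum_{z,\mu}\mu\Res_z\tr(P_{z,\mu}\,\partial_vA)\,dx.
\]
Differentiate again at the origin. The term $\tr(E_\mu\partial_v^2A)$ has no residue. Since $\ell(v)=[A_0,X_v]$, the derivative of the eigenprojector $P_{z,\mu}$ is $[E_\mu,X_v]$. Hence
\[
\partial_v^2a(0)=\sum_z\Res_z\tr\bigl([\Bss,X_v]\,\ell(v)\bigr)\,dx.
\]

A linear map intertwining two operators also intertwines their semisimple parts. So \eqref{eq:inter} and Lemma~\ref{lem:ss} show that $\ell_z(\Jss v)$ is the class of
\[
[\ell(v),\Bss]=[A_0,[X_v,\Bss]].
\]
Therefore $\partial_v^2a(0)=-\Omega(\Jss v,v)$.
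\end{proof}

Thus the Hamiltonian vector field of $Q$ is a nonzero multiple of $\Jss$. We call a series \emph{invariant} if it Poisson commutes with $Q$.

\subsection{Normalization}

\begin{proof}[Proof of Theorem~\ref{thm:birkhoff}]
The form $\Omega$ is nondegenerate, so Theorem~\ref{thm:main} applies. Let $\cR=\cR_\Pi(t)$. By Corollary~\ref{cor:ring}, this ring is stable under $\partial_t$ and under holomorphic germs. In particular, its elements with nonzero constant term are invertible.

\emph{Translation.} Translate $q$ by $h(t,\hbar)$. By Corollary~\ref{cor:ring}, we then have $a\in\cR[[q]]$. Moreover,
\begin{equation}\label{eq:ham}
\cD=\hbar\partial_t+\{H,\,\cdot\,\},\qquad H\in\cR[[q]]\text{ of order}\geq2\text{ in }q.
\end{equation}
This form of $\cD$ persists under any formal symplectic change of variables over $\cR$ fixing the origin. Indeed, $\cD$ is a derivation of the Poisson bracket. So in the new variables $\cD-\hbar\partial_t$ is a symplectic vector field over $\cR$ vanishing at the origin, and it is Hamiltonian by the formal Poincar\'e lemma.

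Write $a=\sum a_k$, with $a_k$ homogeneous of degree $k$ in $q$. The equation $\cD a=0$ shows that $a_0$ is independent of $t$, and we subtract it. It also shows that $J$ annihilates the term of $a_1$ of lowest degree in $(t,\hbar)$. So $a_1=0$. By Lemma~\ref{lem:hess}, $a_2\equiv Q$ modulo $(t,\hbar)$.

\emph{The quadratic term.} Let $\mathfrak z$ be the centralizer of $\Jss$ in $\mathfrak{sp}$. The conjugation map $Sp\times\mathfrak z\to\mathfrak{sp}$ is a submersion at $(1,\Jss)$, so it has a local holomorphic section. Applying this section to $a_2$, suitably scaled, we obtain a linear symplectic change over $\cR$ which makes $a_2$ invariant.

\emph{The higher terms.} The operator $\{a_2,\cdot\}$ now preserves each eigenspace of $\{Q,\cdot\}$ on polynomials of degree $k$. If the eigenvalue is nonzero, it is invertible there over $\cR$, since it is invertible modulo $(t,\hbar)$. So the time-one flow of a homogeneous Hamiltonian of degree $k$ over $\cR$ removes the non-invariant part of $a_k$. We do this for $k=3,4,\dots$. Each Taylor coefficient is affected by finitely many steps. We obtain symplectic variables $w$ over $\cR$ in which $a$ is invariant.

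\emph{The Hamiltonian.} Let $H$ be as in \eqref{eq:ham} for the variables $w$. Let $H^{(\nu)}$ be its component for an eigenvalue $\nu\neq0$ of $\{Q,\cdot\}$. The series $\partial_ta$ is invariant, so $\cD a=0$ gives $\{H^{(\nu)},a\}=0$. The series $a-Q$ has order at least $3$ in $(w,t,\hbar)$. Hence the term of lowest total degree in $H^{(\nu)}$ commutes with $Q$. Since $\nu\neq0$, this forces $H^{(\nu)}=0$. Thus $H$ is invariant.
\end{proof}

\section{Isomonodromic deformations}\label{sec:ex}

\subsection{The residue form and coadjoint orbits}
Let $C=\bP^1$ and $\infty\in D$. The polar parts of order $k$ at a point $b$, with local coordinate $w$, form the dual of the Lie algebra of $GL_n(\bC[w]/w^k)$. A tangent vector to the coadjoint orbit of $A_0\,dx$ is the polar part of $[A_0,Y]\,dx$, with $Y$ holomorphic at $b$. Up to a sign convention, the Kirillov--Kostant form is $\Res_b\tr(A_0[Y,Y'])\,dx$.

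\begin{proposition}\label{prop:kks}
Consider a Lax pair such that $A(x,q,0,0)\,dx$ is rational with poles in $D$. Suppose that, as $q$ varies, its polar part at each $b\in D$ stays in one coadjoint orbit, and that the leading coefficient has a cyclic vector. Then $\Omega$ is the restriction to $V_1$ of the pull-back of the sum of the Kirillov--Kostant forms.
\end{proposition}

\begin{proof}
For $v\in V_1$, the linear equation $\ell(v)=[A_0,X_v]$ is solvable at a generic point. So it has a rational solution. By the residue theorem,
\[
\Omega(v,v')=-\sum_{b\in D}\Res_b\tr\bigl(X_v\,\ell(v')\bigr)\,dx.
\]

Near $b$, write $A_0\,dx=w^{-k}\widetilde A\,dw$. Since $\widetilde A(b)$ has a cyclic vector, $\ad\widetilde A$ has constant rank near $b$. Its image is therefore a subbundle, and $w^k\ell(v)\,dx/dw$ is a holomorphic section of it. Thus $\ell(v)=[A_0,Y]$ with $Y$ holomorphic at $b$. Likewise $\ell(v')=[A_0,Y']$.

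We may replace $X_v$ by $Y$ in the trace. Finally, $\tr(Y[A_0,Y'])=-\tr(A_0[Y,Y'])$.
\end{proof}

\subsection{The Jimbo--Miwa--Ueno equations}
We recall the setting of \cite{JMU} in the form given by Boalch \cite{Bo}. One considers rational forms $A\,dx$, with $\infty$ among the poles, whose leading coefficient at each pole has distinct eigenvalues. Each polar part can be diagonalized. The residues of the diagonal polar parts are fixed. The \emph{times} are their other coefficients and the positions of the poles.

For given times, the phase space is the symplectic quotient by $PGL_n$ of the product of the coadjoint orbits of the polar parts. We use the following two facts.
\begin{enumerate}
\item Along a curve in the space of times, the isomonodromy equations for $\hbar\partial_x+A$ are
\[
\hbar\partial_tA=\hbar\partial_xB+[A,B].
\]
Here $B$ is rational in $x$, with poles among those of $A$. Up to a term independent of $x$, it is determined holomorphically by the polar parts of $A$ and the velocity of the curve \cite{JMU}.
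\item The isomonodromy equations preserve the symplectic forms of the phase spaces \cite{Bo}.
\end{enumerate}
The Schlesinger systems with regular semisimple residues, among them those giving the Garnier systems, are the case of simple poles.

\begin{proof}[Proof of Theorem~\ref{thm:jmu}]
Take a local slice for the action of $PGL_n$, and Darboux coordinates $q$ on it, both depending holomorphically on $t$. Projecting the equations to the slice adds to $B$ a matrix which is independent of $x$ and holomorphic in $(q,t,\hbar)$. By (1), we obtain a system \eqref{eq:ode}. An equilibrium is a zero of $F$ at $\hbar=0$, which we take as the origin.

Let $D$ be the set of poles at $t=0$. The eigenvalues of $A_0$ are distinct near the poles. So $(A,B)$ is a Lax pair in our sense.

Apply (2) to $\partial_x+A/\hbar$ for generic $\hbar$. Dividing $A$ by $\hbar$ only rescales the symplectic form $\omega$. So $F$ is a symplectic vector field for generic $\hbar$, hence for all small $\hbar$. Thus the system is Hamiltonian.

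In particular $J\in\mathfrak{sp}$, so $V_0$ and $V_1$ are orthogonal and $\omega$ is nondegenerate on $V_1$. By Proposition~\ref{prop:kks}, $\Omega=\pm\omega|_{V_1}$. Hence the Lax pair is faithful. If $J$ is invertible, then $\Omega=\pm\omega$.
\end{proof}

\subsection{Example: the first Painlev\'e hierarchy}
Faithfulness can also be checked directly. Consider the $m$-th member of the first Painlev\'e hierarchy, whose linear problem is ramified at infinity. Its Lax pair \cite{KKNT} consists of traceless $2\times2$ polynomial matrices, and $B_{12}$ is a nonzero constant. Up to constant factors, the first row of $A$ consists of
\[
\sum_{j=1}^mv_jx^{m-j}\qquad\text{and}\qquad x^m-\sum_{j=1}^mu_jx^{m-j},
\]
where the $u_j$ and $v_j$ are the unknown functions.

At an equilibrium, $[A_0,B_0]=0$ gives $A_0=r(x)B_0$, with $r$ a polynomial of degree $m$. Since $\det B_0$ has degree one, the eigenvalues of $A_0$ are generically distinct. If $\ell_z(v)=0$ for all $z\in\bC$, then $r$ divides $\ell(v)$. The first row of $\ell(v)$ has degree less than $m$, so it vanishes, and $v=0$. Thus Theorem~\ref{thm:main} applies for every $m$.

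\begin{example}
For $\hbar^2\ddot q=6q^2+t$ at the time $t=-6q_0^2\neq0$, the spectral curve is
\[
\lambda^2=4(x-q_0)^2(x+2q_0).
\]
The form $\lambda\,dx$ has the primitive $\frac45(x-3q_0)(x+2q_0)^{3/2}$. The only nonzero periods come from passing between the two sheets at $x=q_0$. Hence
\[
\Pi=\frac{48\sqrt3}5\,q_0^{5/2}\,\bZ.
\]
Up to sign, the generator is the instanton action $\int_0^t\sqrt{12q_0}\,dt$. We recover the endless continuability known for Painlev\'e I \cite{AMNO1}.
\end{example}

\end{document}
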